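# Integrality, Rationality and Congruence Subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The characters of a rational conformal field theory are modular functions for a congruence subgroup. We show that rationality need not be assumed, because it follows from integrality and modular covariance. If a square-summable family of $q$-series, with integer coefficients and arbitrary real exponents, transforms under $\tau\mapsto-1/\tau$ by a bounded operator, then the family is finite, the exponents are rational, and each series is fixed by a congruence subgroup. This extends the vector-valued unbounded denominators theorem to infinite rank. We also prove that a modular invariant partition function of polynomial growth is rational exactly when its conformal weights have no accumulation point. As an application, only finitely many character vectors have a diagonal partition function below a given bound on the square torus.

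## 1. Introduction

The characters of a conformal field theory are series
$$\chi_\lambda(\tau)=q^{h_\lambda}\sum_{n\ge0}d_{\lambda,n}\,q^n,\qquad d_{\lambda,0}\ne0,\quad q=e^{2\pi i\tau},\tag{1}$$
indexed by the primary fields $\lambda\in\Phi$. Here $h_\lambda$ is the conformal weight minus $c/24$, and the $d_{\lambda,n}$ are integers. The translation $\tau\mapsto\tau+1$ acts on them by the diagonal matrix $T=(e^{2\pi ih_\lambda})$, and one asks for a matrix $S$ with
$$\chi_\lambda(-1/\tau)=\sum_{\mu\in\Phi}S_{\lambda\mu}\,\chi_\mu(\tau).\tag{2}$$
In a rational theory (RCFT) the set $\Phi$ is finite.

For finite $\Phi$ the arithmetic of (2) is now well understood. Anderson–Moore [AM] and Vafa [V] showed that the $h_\lambda$ are rational, so that $T$ has some finite order $N$. Coste and Gannon [CG] conjectured that the representation of $\Gamma={\rm SL}_2(\mathbb Z)$ is always trivial on the principal congruence subgroup $\Gamma(N)$, and proved this for odd $N$. The conjecture was settled, in different frameworks, by Bantay [By], Xu [X], Ng–Schauenburg [NS] and Dong–Lin–Ng [DLN].

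Coste and Gannon also proposed a reason for it. By a conjecture going back to Atkin and Swinnerton-Dyer [AS], the integrality of the $d_{\lambda,n}$ should already force the characters to be congruence. That conjecture, and its version for finite-dimensional representations, were proved by Calegari, Dimitrov and Tang [CDT].

In this paper we ask whether the finiteness of $\Phi$ has to be assumed at all. Our main results are Theorems 4 and 6.

* **Theorem 4** says that if $\sum|\chi_\lambda|^2$ converges locally uniformly and $S$ is a bounded operator on $\ell^2(\Phi)$, then $\Phi$ is finite and the characters have level $N$. In particular, there is no irrational diagonal modular invariant.
* **Theorem 6** concerns partition functions which are not presented in terms of characters. Under a polynomial growth condition, if only finitely many conformal weights lie below an explicit bound, then the partition function is a finite sum of products of congruence modular functions.

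The bounds in Theorem 4 are uniform, and this gives a finiteness theorem for RCFTs, unitary or not (Corollary 8).

The argument of [CDT] does not apply directly to these questions. It needs $T$ to have finite order. That is supplied by [AM], which needs a differential equation, and hence finite rank. For us $T$ may a priori have infinitely many eigenvalues, none of them a root of unity. There is also a familiar argument that $\Phi$ is finite when $S$ is unitary and $S_{0\lambda}\ge S_{00}>0$. Those inequalities come from the operator product and from positivity, and we assume neither.

Accumulation of conformal weights has been studied in the modular bootstrap [CLWY, BOSW]. Pal, Qiao and Rychkov [PQR] proved that it occurs in unitary theories with $c>1$ whose non-vacuum Virasoro primaries have a twist gap. Theorem 6 is complementary: it allows any chiral algebra and needs no positivity, but it imposes a growth condition. Kaidi and Perlmutter [KP] advocated integrality as a bootstrap constraint, and a polynomial bound of a similar kind enters the classification at $c=1$ in [EL].

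Our new tool is Theorem 2, an approximate valence formula which involves no group. The classical formula says that a nonzero modular form cannot vanish to very high order at a cusp. Suppose we know only that a function has few low frequencies at each cusp. We show that if it vanishes to order $H$ at $i\infty$, then its leading coefficient is smaller than a large negative power of $H$. For large $H$, an integer this small is zero.

We prove these results in §2, draw consequences in §3, and test the hypotheses against examples in §4.

## 2. When a modular invariant is rational

### *2.1. Spectra at the cusps*

Write $e(z)=e^{2\pi iz}$ and $\tau=x+iy\in\mathbb H$, and let $\Delta=q\prod(1-q^n)^{24}$. Fractions $a/b$ are always reduced, with $b\ge1$.

Fix an integer $w\ge0$ and a real number $A\ge w/2$, and put $\kappa=2A-w$. Let $f$ be holomorphic on $\mathbb H$ with $|f(\tau)|\le y^{-A}$. Its weight $w$ expansion at the cusp $a/b$ is
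$$g(z)=(bz)^{-w}f\Big(\frac ab-\frac1{b^2z}\Big),\qquad\text{and}\qquad |g(z)|\le|bz|^{\kappa}({\rm Im}\,z)^{-A}.\tag{3}$$
Up to sign and a real translation, $g$ is $f|_w\gamma$ for any $\gamma\in\Gamma$ with $\gamma\infty=a/b$.

By the Paley–Wiener–Schwartz theorem there is a tempered distribution $\hat g$, supported in $[0,\infty)$, such that $s\mapsto g(s+iY)$ has Fourier transform $e^{-2\pi\xi Y}\hat g(\xi)$ for every $Y>0$. We call the support of $\hat g$ the *spectrum of $f$ at $a/b$*. The same definition applies to constant multiples of $f$.

We will use two immediate properties.

* If $g=\sum c_\xi e(\xi z)$ converges absolutely, then the spectrum lies in the closure of the set of exponents.
* Having spectrum in a given closed set is preserved by linear combinations, and by pointwise limits of functions obeying a common bound $By^{-A}$.

### *2.2. A contour*

We need a variant of Rademacher's path [R], in which the Ford circles are shrunk by amounts depending on their denominators. For real $Q\ge1$ put
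$$Y_{a/b}(\tau)=\frac y{|b\tau-a|^2},\qquad E(\tau)=\sum_{b\le Q}\ \sum_{(a,b)=1}Y_{a/b}(\tau),$$
$$\Omega=\{\tau:\ y>Q^{-2},\ \text{and}\ Y_{a/b}(\tau)<Q/b\ \text{whenever}\ b\le Q\}.$$
Thus $\Omega$ is a half-plane from which we have removed discs of diameter $1/(bQ)$, tangent to the real axis at the points $a/b$. It has period 1 and contains the region $y>1$.

**Lemma 1.** *With absolute implied constants:*

*(a) $E$ is a harmonic function of $q$ in the unit disc, with value $\frac6\pi\log Q+O(1)$ at $q=0$.*

*(b) For each $\tau\in\partial\Omega$ there is a fraction $a/b$, with $b\le Q$, such that $Y=Y_{a/b}(\tau)$ satisfies*
$$\tfrac14\le Y\le Q/b,\qquad Q^2y\le Y+1,\qquad E(\tau)\le Y+O(1).$$

*Proof.* The function $E$ is harmonic and has period 1. As $y\to\infty$ it tends uniformly to $\pi\sum_{b\le Q}\varphi(b)/b^2$. This gives (a).

For (b), suppose first that $Y_{a/b}(\tau)=Q/b$ for some $b\le Q$. Then $|\tau-a/b|\le1/(bQ)$, and so $Q^2y\le Y$. Otherwise $y=Q^{-2}$. Dirichlet's theorem then gives $a/b$ with $b\le Q$ and $|bx-a|\le1/Q$, whence $Y\ge\frac14$. In both cases the first two assertions hold, and
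$$|b\tau-a|\le2/Q,\qquad y\le1/(bQ).$$

Sort the other fractions $a'/b'$ with $b'\le Q$ according to the nonzero integer $\nu=a'b-ab'$. For given $\nu$, the denominator $b'$ lies in a single class mod $b$ and determines $a'$. So each $\nu$ occurs at most $2Q/b$ times. We have
$$b(b'\tau-a')=b'(b\tau-a)-\nu .$$

If $|\nu|\ge4$, this gives $|b'\tau-a'|\ge|\nu|/(2b)$. These fractions contribute at most
$$\sum_{|\nu|\ge4}\frac{2Q}b\cdot\frac{4b^2y}{\nu^2}=O(1).$$

For $|\nu|\le3$, put $z=-1/(b(b\tau-a))$, so that ${\rm Im}\,z=Y$. The same identity gives $Y_{a'/b'}(\tau)=Y/|b'/b+\nu z|^2$. For fixed $\nu$, the numbers $b'/b$ lie in one coset of $\mathbb Z$. Their total contribution is therefore at most $\pi/|\nu|+1/(\nu^2Y)\le\pi+4$. ∎

### *2.3. An approximate valence formula*

**Theorem 2.** *Fix $w$ and $A$ as in §2.1, an integer $n\ge0$ and a real number $X\ge6$. There is a constant $C=C(w,A,n,X)$ with the following property. Let $H\ge1$ be real, and let*
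$$f(\tau)=q^H(d_0+d_1q+d_2q^2+\cdots)$$
*be holomorphic on $\mathbb H$, with $|f(\tau)|\le y^{-A}$. Suppose that at each rational cusp the spectrum of $f$ has at most $n$ points in $[0,X]$. Then*
$$|d_0|\le C\,H^{A-X}.$$

Without the condition on the spectra, the best possible bound is of order $H^A$, as the multiples of $q^H$ show. The low frequencies may depend on the cusp and may be arbitrarily close together. Nothing is assumed about the spectrum above $X$.

*Proof.* Implied constants depend only on $w,A,n,X$. Since $|d_0|\le e^{2\pi H}$, we may assume $H\ge X/4$. Define $Q\ge1$ by
$$H=XQ^2/4 .$$
Apply the maximum principle to $q^{-H}f$ on the region $y\ge1/(2Q^2)$. It gives
$$|f(\tau)|\ll Q^{2A}e^{-2\pi Hy}\qquad\big(y\ge1/(2Q^2)\big).\tag{4}$$

Fix $a/b$ with $b\le Q$, and put $R=Q/b\ge1$. Our first aim is to transfer the smallness (4) to this cusp. Writing $Y=Y_{a/b}(\tau)$, we claim that
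$$|f(\tau)|\ll Q^{2A}e^{-\pi(X-1)Y}\qquad\text{if }\ y\ge Q^{-2}\ \text{ and }\ \tfrac14\le Y\le R.\tag{5}$$

*Step 1: separating the low frequencies.* Let $g$ be as in (3), and put $\delta=1/(n+1)$. Some interval $(u,u+\delta)\subset(X-1,X)$ misses the spectrum. Take a smooth function $\psi$ which vanishes on $(-\infty,u+\delta/2]$ and equals 1 on $[u+3\delta/4,\infty)$. We take it to be a translate of a function depending only on $\delta$. Write $g=P+t$, where $\hat t=\psi\hat g$, and put $v=u+\delta/4$.

On the line ${\rm Im}\,z=Y\ge\frac14$, the function $t$ is the convolution of $g(\cdot+i/8)$ with the kernel whose Fourier transform is $\psi(\xi)e^{-2\pi\xi(Y-1/8)}$. Integration by parts bounds this kernel by $O\big((1+|s|)^{-\kappa-2}e^{-2\pi vY}\big)$. Hence, by (3),
$$|t(z)|\ll|bz|^\kappa e^{-2\pi v\,{\rm Im}\,z}\qquad({\rm Im}\,z\ge\tfrac14).\tag{6}$$

The distribution $\hat P$ is supported on at most $n$ points $\xi\in[0,u]$, so $P(z)=\sum p_\xi(z)e(\xi z)$ with polynomials $p_\xi$. Since $P$ is $O(|z|^\kappa)$ on horizontal lines, these have degree at most $\kappa$. Thus $P$ is killed by an operator $\prod_{l=1}^L(D-\xi_l)$, where $D=\frac1{2\pi i}\frac d{dz}$, $L\le n(\kappa+1)$ and $\xi_l\in[0,u]$.

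Any such $P$ obeys an inequality of Turán type (compare [T]). For all $z_0,\zeta\in\mathbb C$,
$$|P(z_0+\zeta)|\ll(1+|\zeta|)^L\max\big(1,e^{-2\pi u\,{\rm Im}\,\zeta}\big)\max_{0\le s\le1}|P(z_0+is)|.\tag{7}$$
Indeed, translation by $\zeta$ is the operator $e(\zeta D)$. On the solution space it equals $p(D)$, where $p$ is the Newton interpolation polynomial of $\xi\mapsto e(\zeta\xi)$ at the nodes $\xi_l$. The divided differences are bounded by the derivatives of this function on $[0,u]$, which accounts for the first two factors in (7).

It remains to bound the Cauchy data of $P$ at $z_0$ by the last factor. That factor is a norm on the $L$-dimensional space of Cauchy data, and it depends continuously on $(\xi_l)\in[0,X]^L$. By compactness the comparison is uniform, and (7) follows.

*Step 2: the low frequencies are small.* Let $z=iY$ with $R/2\le Y\le R/2+1$. Then $Q/2\le|bz|\le3Q/2$. The corresponding point $a/b+i/(b^2Y)$ has imaginary part at least $2/(3Q^2)$, and
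$$\frac H{b^2Y}=\frac{XR^2}{4Y}\ge X\Big(\frac R2-1\Big).$$
So (4) gives $|g(z)|\ll Q^\kappa e^{-\pi XR}$. Together with (6), this shows that $|P(z)|\ll Q^\kappa e^{-\pi vR}$ on this segment.

Now let $\tau$ be as in (5), and write $\tau=a/b-1/(b^2z)$. Then
$${\rm Im}\,z=Y,\qquad|bz|=\sqrt{Y/y}\le Q\sqrt Y,\qquad f(\tau)=(bz)^w\big(P(z)+t(z)\big).$$
In particular $|z|\le R^{3/2}$. Apply (7) with $z_0=iR/2$. Since $0\le Y\le R$, we have
$$e^{-\pi uR}\max\big(1,e^{2\pi u(R/2-Y)}\big)\le e^{-\pi uY},$$
and therefore
$$|(bz)^wP(z)|\ll Q^{2A}R^{2L+w/2}e^{-\pi(v-u)R}e^{-\pi uY}\ll Q^{2A}e^{-\pi uY}.$$
By (6) we also have
$$|(bz)^wt(z)|\ll Q^{2A}Y^Ae^{-2\pi vY}\ll Q^{2A}e^{-\pi uY}.$$
As $u\ge X-1$, this proves (5).

*Step 3: summing over the cusps.* Put $\theta=\pi(X/2-1)$ and
$$U(\tau)=\log|f(\tau)|+2\pi Hy+\theta E(\tau).$$
This is a subharmonic function of $q$ in the unit disc. On $\partial\Omega$, Lemma 1(b) and (5) give
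$$U\le2A\log Q-\pi(X-1)Y+\tfrac\pi2XY+\theta Y+O(1)=2A\log Q+O(1).$$
By the maximum principle the same bound holds at $q=0$. By Lemma 1(a), this reads
$$\log|d_0|+(3X-6)\log Q\le2A\log Q+O(1).$$
Finally, $3X-6\ge2X$ and $Q^2=4H/X$. ∎

Each cusp separately improves the trivial bound only by a constant factor. The power of $H$ comes from the divergence of $\sum\varphi(b)/b^2$.

### *2.4. The finite-dimensional case*

The next statement combines known results. We use the following three.

* **[CDT, Theorem 1.0.1].** Let $f\in\mathbb Z[[q^{1/N}]]$ be holomorphic on $\mathbb H$, modular of integral weight for a finite-index subgroup of $\Gamma$, and meromorphic at the cusps. Then $f$ is modular for a congruence subgroup.
* **[CDT, §7.3].** Consider a holomorphic vector-valued modular form of even weight and moderate growth, for a finite-dimensional representation of ${\rm PSL}_2(\mathbb Z)$ in which $T$ is semisimple. Any component lying in $\mathbb Z[[q]]$ is a modular form for a congruence subgroup.
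* **[W].** A normal congruence subgroup of $\Gamma$ which contains $-I$ and $\left(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\right)$ contains $\Gamma(N)$.

The rationality of the exponents is due to Anderson and Moore [AM]. We include a version of their argument adapted to our hypotheses.

**Proposition 3.** *Let $W$ be a finite-dimensional $\Gamma$-stable space of holomorphic functions on $\mathbb H$, with a basis $f_l\in q^{\alpha_l}\mathbb Z[[q]]$, where $\alpha_l\in\mathbb R$. Then the $\alpha_l$ are rational. If $N$ is their common denominator, then $W$ consists of modular functions for $\Gamma(N)$.*

*Proof.* The Wronskian construction presents $W$ as the solution space of a monic linear differential equation in $d/dj$. Its coefficients are $\Gamma$-invariant, and are meromorphic on $\mathbb H$ and at the cusp. So they lie in $\mathbb C(j)$.

Let $\phi$ be a field automorphism of $\mathbb C$, and apply it to the $q$-expansions in this equation. We obtain an equation over $\mathbb C(j)$, of the same order, which is solved by the functions
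$$e(\delta_l\tau)f_l(\tau),\qquad\delta_l=\phi(\alpha_l)-\alpha_l .$$
These are linearly independent, because $\delta_l$ depends only on $\alpha_l$ mod $\mathbb Z$, and $\phi$ keeps distinct classes mod $\mathbb Z$ distinct. Their span $W'$ is therefore the full solution space, and so is $\Gamma$-stable.

Replacing $\tau$ by $-1/\tau$, we find nonzero $F\in W$ and $F'\in W'$ with $e(-\delta_l/\tau)F(\tau)=F'(\tau)$. Hence
$$\frac{(F'-F)(iy)}{F(iy)}=e^{-2\pi\delta_l/y}-1 .$$
Suppose $\delta_l\ne0$. As $y\to\infty$, the right side is asymptotic to $-2\pi\delta_l/y$. The left side has the form $e^{\beta y}(p(y)+o(1))$, with $\beta$ real and $p$ a nonzero trigonometric polynomial. Such a function either decays exponentially or does not tend to 0, a contradiction. So $\alpha_l$ is fixed by every $\phi$, and is rational.

Choose an integer $m$ with all $\alpha_l+m>0$. Then $(\Delta^mf_l)^N\in\mathbb Z[[q]]$ is a component of the $N$th tensor power of the vector-valued form $(\Delta^mf_l)_l$. By the second result above, $f_l^N$ is fixed by a finite-index subgroup. That subgroup multiplies $f_l$ by a character of finite order, so $f_l$ is itself fixed by a finite-index subgroup. It is meromorphic at the cusps because its translates lie in $W$.

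The first result, applied to $\Delta^mf_l$, now shows that the kernel of $\Gamma$ on $W$ is a congruence subgroup. The third gives its level. ∎

### *2.5. The congruence property for infinitely many characters*

**Theorem 4.** *Let $\chi=(\chi_\lambda)_{\lambda\in\Phi}$ be a countable family of series (1), with $h_\lambda\in\mathbb R$, $d_{\lambda,n}\in\mathbb C$ and $|d_{\lambda,0}|\ge1$. Suppose that*
$$M(y):=\sum_{\lambda,n}|d_{\lambda,n}|^2e^{-4\pi(h_\lambda+n)y}<\infty\qquad\text{for all }y>0,$$
*and that (2) holds for a bounded operator $S$ on $\ell^2(\Phi)$. Choose $B\ge1$ with $\|S\|\le B$ and $M(\frac14)\le B$.*

*(a) The set $\Phi$ is finite. Its cardinality and all the $|h_\lambda|$ are bounded in terms of $B$ alone.*

*(b) If the $d_{\lambda,n}$ are integers, then the $h_\lambda$ are rational, and each $\chi_\lambda$ is a modular function for $\Gamma(N)$, where $N$ is the order of $T$.*

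*(c) For each $B$ there are, up to relabelling, only finitely many families as in (b).*

Note that $M(y)=\int_0^1\sum_\lambda|\chi_\lambda(x+iy)|^2dx$. So the finiteness of $M$ is automatic when $\sum|\chi_\lambda|^2$ converges locally uniformly.

*Proof.* Implied constants depend only on $B$. The bound on $M(\frac14)$ gives
$$\#\{\lambda:h_\lambda\le s\}\le Be^{\pi s}\qquad(s\in\mathbb R).\tag{8}$$
In particular there is an integer $m\ge1$, depending only on $B$, with all $h_\lambda+m\ge1$. Consider the $\ell^2(\Phi)$-valued function $F=\Delta^m\chi$, and put $w=12m$. We verify the hypotheses of Theorem 2 for its components.

The growth estimate follows the usual argument for vector-valued forms [KM]. By Cauchy–Schwarz, $\|F(\tau)\|\ll e^{-2\pi y}$ for $y\ge\frac12$. The function $\Psi(\tau)=y^{w/2}\|F(\tau)\|$ has period 1 and satisfies $\Psi(\tau)\le B\,\Psi(-1/\tau)$.

If $y<\frac12$ and $|x|\le\frac12$, then ${\rm Im}(-1/\tau)>2y$. So any $\tau$ with $y<\frac12$ can be moved into the region $y\ge\frac12$ using at most $\log_2(1/y)$ inversions. Consequently
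$$\|F(\tau)\|\ll y^{-A}\quad\text{on }\mathbb H,\qquad A=6m+\log_2B .$$

Next write $\chi=\sum_hv_hq^h$ with $v_h\in\ell^2(\Phi)$. The finiteness of $M$ shows that both $\sum_h\|v_h\|^2e^{-2\pi hy}$ and $\sum_{\lambda,n}e^{-2\pi(h_\lambda+n)y}$ converge. By Cauchy–Schwarz, the series for $\chi$ converges absolutely.

For each $\gamma\in\Gamma$ we have $F|_w\gamma=\rho F$, where the bounded operator $\rho$ is a word in $S$ and $T^{\pm1}$. So at every cusp, every component of $F$ has spectrum in the discrete set $\bigcup_\lambda(h_\lambda+m+\mathbb Z_{\ge0})$. Take $X=A+1$. By (8), this set has $O(1)$ points in $[0,X]$.

Theorem 2, applied to a constant multiple of $\Delta^m\chi_\lambda$, now gives
$$1\le|d_{\lambda,0}|\ll(h_\lambda+m)^{-1}.$$
Thus the $h_\lambda$ are bounded, and (8) proves (a). Part (b) follows from Proposition 3, applied to the span $W$ of the $\chi_\lambda$.

For (c) we first bound $N$, using the relation between $T$ and the Galois action emphasised in [CG]. In ${\rm SL}_2(\mathbb Z/N)$ the matrix $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ is conjugate to its $\ell^2$th power, for every $\ell$ prime to $N$. So if $T$ has an eigenvalue of order $k$, then the number of squares in $(\mathbb Z/k)^\times$ is at most $\dim W\le|\Phi|$. That number tends to infinity with $k$. Hence $k$, and therefore $N$, is bounded.

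Each $\Delta^m\chi_\lambda$ is now a cusp form of weight $12m$ and bounded level, so it is determined by a bounded number of its first coefficients. These are bounded integers, since $M(\frac14)\le B$. ∎

### *2.6. General partition functions*

By a *partition function* we mean an absolutely convergent series on $\mathbb H\times\mathbb H$,
$$Z(\tau,\sigma)=\sum_{h,k\in\mathbb R}d(h,k)\,e(h\tau+k\sigma),\qquad d(h,k)\in\mathbb Z,$$
whose exponents are bounded below, and for which $Z(\tau,-\bar\tau)$ is $\Gamma$-invariant. The $d(h,k)$ may be negative.

Convergence and integrality imply that a bounded region contains only finitely many pairs $(h,k)$ with $d(h,k)\ne0$. The *weights*, meaning the individual numbers $h$ and $k$ which occur, may nevertheless accumulate. By analytic continuation,
$$Z(\gamma\tau,\gamma'\sigma)=Z(\tau,\sigma)\qquad(\gamma\in\Gamma),\tag{9}$$
where $\gamma'$ is $\gamma$ with its off-diagonal entries negated. In particular $h-k\in\mathbb Z$ whenever $d(h,k)\ne0$.

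As in [AM], we call $Z$ *rational* if it is a finite sum of products of a function of $\tau$ with a function of $\sigma$. We call $Z$ *tempered, with exponent $A$*, if
$$|\Delta(\tau)^m\Delta(\sigma)^mZ(\tau,\sigma)|\le B\,({\rm Im}\,\tau\;{\rm Im}\,\sigma)^{-A}\tag{10}$$
for some constant $B$ and some positive integer $m\le A/6$, chosen so that all weights are at least $1-m$.

Since no characters are given, we apply Theorem 2 to determinants, in the manner of Borel's rationality criterion.

**Lemma 5.** *Let $w,A,n,X,C$ be as in Theorem 2. Let $f_1,\dots,f_r$ be linearly independent $q$-series with integer coefficients, whose exponents are at least 1 and lie in a single class mod $\mathbb Z$. Suppose that $|f_l(\tau)|\le B_ly^{-A}$, and that at each cusp the union of their spectra has at most $n$ points in $[0,X]$. Let $h_1<\dots<h_r$ be the leading exponents of the nonzero elements of their span. Then*
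$$\prod_{j=1}^rh_j^{X-A-1}\le C^r\prod_{l=1}^rB_l .$$

*Proof.* Form the matrix whose $(h,l)$ entry is the coefficient of $q^h$ in $f_l/B_l$. The rows $h_1,\dots,h_r$ are independent, and every row $h<h_j$ is a combination of the rows $h_1,\dots,h_{j-1}$. Let $M_j$ be the largest absolute value of a $j\times j$ minor on the rows $h_1,\dots,h_j$, and put $M_0=1$.

Expand such a minor along its last row. This exhibits it as the coefficient of $q^{h_j}$ in a combination $f$ of $j$ of the functions $f_l/B_l$, with multipliers bounded by $M_{j-1}$. The earlier coefficients of $f$ are determinants with dependent rows, so they vanish. Also $|f|\le jM_{j-1}y^{-A}$, and $j\le h_j$. Theorem 2 therefore gives
$$M_j\le C\,h_j^{A+1-X}M_{j-1}.$$
On the other hand, $M_r\prod B_l$ is a positive integer. ∎

**Theorem 6.** *Let $Z$ be a tempered partition function with exponent $A$, and suppose that only finitely many of its weights are below $2A+2$. Then all its weights are rational, and $Z$ is a finite sum of products of modular functions for some $\Gamma(N)$.*

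*Consequently, a partition function is rational if and only if it is tempered and its weights have no accumulation point.*

*Proof.* Put $w=12m$ and $X=2A+2$, and write
$$G(\tau,\sigma)=\Delta(\tau)^m\Delta(\sigma)^mZ(\tau,\sigma)=\sum_{h,k}D(h,k)\,e(h\tau+k\sigma)=\sum_kf_k(\tau)\,e(k\sigma).$$
The $D(h,k)$ are integers, and they vanish unless $h,k\ge1$ and $h-k\in\mathbb Z$. Let $\Sigma$ be the closure of the set of all $h$ and $k$ occurring in $G$. It has finitely many points in $[0,X]$.

The column $f_k(\tau)$ is the mean value of $G(\tau,\sigma)e(-k\sigma)$ along the line ${\rm Im}\,\sigma=1/k$. So (10) gives
$$|f_k(\tau)|\le e^{2\pi}Bk^Ay^{-A}.$$
The averages over finite segments of that line obey the same bound.

By (9), for fixed $\sigma$ the function $G(\cdot,\sigma)|_w\gamma$ is a constant multiple of $G(\cdot,\gamma'^{-1}\sigma)$. Hence $G(\cdot,\sigma)$ has spectrum in $\Sigma$ at every cusp. So do its averages over finite segments, and so does their limit $f_k$. The same statements hold for the rows of $D$.

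The matrix $D$ is block diagonal, with one block for each class mod $\mathbb Z$. Take a nonzero block and truncate it to $h,k\le K$, with $K$ large enough that the truncation has rank $r\ge1$. Let $h_1<\dots<h_r$ index those of its rows which are not combinations of earlier rows, and define $k_1<\dots<k_r$ likewise for columns.

The columns $k_j$ span the column space of the truncation. Therefore the $h_j$ are the leading exponents in the span of $f_{k_1},\dots,f_{k_r}$. Lemma 5, and its counterpart for rows, give
$$\prod h_j^{A+1}\le C_1^r\prod k_j^A,\qquad\prod k_j^{A+1}\le C_1^r\prod h_j^A,$$
where $C_1$ depends neither on the block nor on $K$. Multiplying them, we get
$$(r!)^2\le\prod_{j=1}^rh_jk_j\le C_1^{2r}.$$

So $r$ is bounded, and then so are all the $h_j$ and $k_j$, uniformly in the block and in $K$. Thus each block has finite rank. Moreover the minor $\det D(h_i,k_j)$ is nonzero, so each nonzero block has a nonzero entry in one fixed bounded region. There are only finitely many such entries. Hence $D$ has finite rank.

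The $f_k$ therefore span a finite-dimensional space. It is closed under pointwise limits, so it coincides with the span of the functions $G(\cdot,\sigma)$. By (9), the span of the $\Delta^{-m}f_k$ is $\Gamma$-stable. Proposition 3 applies to it, and likewise to the rows. This proves the first statement.

For the last statement, it remains to consider a rational $Z$. Its columns and its rows span finite-dimensional $\Gamma$-stable spaces, so Proposition 3 applies to both. The weights then have bounded denominator, and (10) holds with $A=6m$ because cusp forms of weight $12m$ are $O(y^{-6m})$. ∎

### *2.7. Further problems*

* We have not proved Theorem 6 without (10), and (10) is a real restriction. We do not expect it to hold for a theory with $c>1$ and only Virasoro symmetry, which is the setting of [PQR]. Do the weights accumulate in every irrational compact unitary theory?
* The threshold $2A+2$ has not been optimised. For unitary theories, the bootstrap arguments of [BOSW] suggest an accumulation point at conformal weight at most $c/24$.
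* Can all tempered partition functions be classified? Those of the free bosons (§4.1) give irrational examples.
* We have assumed modular covariance throughout. In particular, our results do not decide whether a rational vertex operator algebra must satisfy Zhu's $C_2$ condition [Z], a question raised again in [CG].

## 3. Some consequences

### *3.1. Positive semidefinite invariants*

Theorem 4 covers every diagonal invariant $\sum|\chi_\lambda|^2$ of integral series with $M(y)<\infty$. Indeed, invariance and analytic continuation show that $\chi(\tau)\mapsto\chi(-1/\tau)$ preserves inner products. It therefore extends to an operator $S$ of norm at most 1.

Theorem 6 shows that we do not even need the individual characters to be integral.

**Corollary 7.** *If the matrix $d(h,k)$ of a partition function $Z$ is symmetric and positive semidefinite, then $Z$ is a finite sum of products of modular functions for some $\Gamma(N)$.*

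*Proof.* If $h$ is a weight, then $d(h,h)\ne0$. So the weights have no accumulation point.

Choose $m\ge1$ with all weights at least $1-m$. The function $y^{12m}|\Delta(\tau)|^{2m}Z(\tau,-\bar\tau)$ is $\Gamma$-invariant and vanishes at the cusp, so it is bounded. By Cauchy–Schwarz,
$$|Z(\tau,\sigma)|^2\le Z(\tau,-\bar\tau)\,Z(-\bar\sigma,\sigma).$$
This gives (10) with $A=6m$, and Theorem 6 applies. ∎

### *3.2. A finiteness theorem for RCFTs*

Call a finite family (1) a *character vector* if its coefficients are non-negative integers and $Z_\chi=\sum|\chi_\lambda|^2$ is $\Gamma$-invariant. Its effective central charge is $\tilde c=-24\min h_\lambda$. Let $n_\chi$ be the sum of all $d_{\lambda,n}$ with $h_\lambda+n\le\tilde c/24+1$. In an RCFT, $n_\chi$ counts the states, in all sectors, whose conformal weight exceeds the minimum by at most $\tilde c/12+1$.

**Corollary 8.** *For each $B$ there are only finitely many character vectors with*

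*(a) $\tilde c\le B$ and $n_\chi\le B$; or with*

*(b) $Z_\chi(i)\le B$.*

*Proof.* For (a) we bound the heavy states by the light ones, following [HKS]. Write $Z_\chi(iy)=\sum e^{-2\pi\varepsilon y}$. The sum runs over pairs of states in the same sector, and $\varepsilon$ is the sum of their two exponents.

There are at most $n_\chi^2$ terms with $\varepsilon\le1$, and always $\varepsilon\ge-\tilde c/12$. For $\varepsilon>1$ we have $e^{-8\pi\varepsilon}\le\frac12e^{-\pi\varepsilon/2}$. Hence
$$Z_\chi(i/4)=Z_\chi(4i)\le n_\chi^2e^{2\pi\tilde c/3}+\tfrac12Z_\chi(i/4).$$
This bounds $Z_\chi(i/4)$, and with it $M(\frac14)\le Z_\chi(i/4)$. By §3.1 we may take $\|S\|\le1$, so Theorem 4(c) applies.

In case (b) we have $e^{\pi\tilde c/6}\le B$ and $n_\chi\le Be^{4\pi(\tilde c/24+1)}$, so we are reduced to (a). ∎

The characters of a simple, self-dual, rational, $C_2$-cofinite vertex operator algebra of CFT type form a character vector [Z, DLN]. So either bound in Corollary 8 leaves only finitely many possibilities for its central charge, its characters and its number of irreducible modules. By [Hu] and rank-finiteness [BNRW], it also leaves only finitely many possibilities for its modular tensor category. The algebra need not be unitary.

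## 4. Examples

### *4.1. The compactified boson*

For a radius $\varrho>0$, put $p_\pm=k/\varrho\pm l\varrho/2$ and
$$Z_\varrho(\tau,\sigma)=\frac1{\eta(\tau)\eta(\sigma)}\sum_{k,l\in\mathbb Z}e\big(\tfrac12p_+^2\tau+\tfrac12p_-^2\sigma\big).$$
The lattice sum grows at most polynomially in $1/{\rm Im}\,\tau$ and $1/{\rm Im}\,\sigma$, so $Z_\varrho$ is tempered. When $\varrho^2$ is irrational, its weights are dense in $[-\frac1{24},\infty)$ and it is not rational. The condition on the weights in Theorem 6 therefore cannot be dropped.

When $\varrho^2$ runs over the rationals in $[2,3]$, we get infinitely many rational theories with $Z_\varrho(i,i)$ bounded. So Corollary 8(b) would be false if the diagonal invariant were replaced by an arbitrary physical one.

### *4.2. Small leading coefficients*

For each $n\ge1$, take the $2n$ characters of the lattice theory $\sqrt{2n}\,\mathbb Z$ and multiply them by $2^{-n}$. The union of these families has $M(y)<\infty$ for all $y>0$, and it transforms by a unitary $S$. It is infinite, and $T$ has infinite order. Thus modular covariance alone does not give Theorem 4(a), and some lower bound on the leading coefficients is necessary.

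### *4.3. Noncongruence families*

The fifth root of Legendre's modular function is fixed by a noncongruence subgroup of finite index, and by no congruence subgroup; this goes back to Klein (see the introduction of [CDT]). Its translates span a finite-dimensional space, which has a basis of $T$-eigenfunctions with leading coefficient 1. This basis satisfies the hypotheses of Theorem 4(a), but not the conclusion of (b). So finiteness needs only a lower bound on the leading coefficients, whereas the congruence property uses the integrality of all of them.
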